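\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Soliton ensembles can miss the semiclassical limit of focusing NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Much of the rigorous theory of the semiclassical focusing nonlinear Schr\"odinger equation concerns soliton ensembles, in which the scattering data are replaced by their reflectionless WKB approximation. It has been an open question whether this replacement preserves the limit at positive times. We show that in general it does not, even for real analytic, even, bell-shaped Schwartz data. It also fails for Talanov's semicircle data: the ensemble collapses to a point, but the solution of the Cauchy problem does not follow Talanov's solution at any positive time. The reason is a universal law at square root edges. If the initial density is $\beta x+O(x^2)$ for $x>0$, is analytic there, and vanishes for $x<0$, then the mass to the left of $x$ at time $t$ is asymptotically $\sqrt3\,(x/t)^4/(\pi\beta)+O(x^5)$. The proof uses the exact reflection coefficient to exchange the eigenvalues for a sparse string of resonances.
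\end{abstract}

\maketitle

\section{Introduction and background}
We consider the limit $\eps\downarrow0$ of the Cauchy problem for the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
 i\eps\psi_t+\frac{\eps^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad \psi(x,0)=q(x),
\end{equation}
where $q\geq0$ does not depend on $\eps$. Our main examples are the semicircle $A_0$ and its regularizations $A_\delta>0$, defined by
\begin{equation}\label{family}
 A_0(x)=\sqrt{(1-x^2)_+},\qquad A_\delta(x)^2+\delta\log A_\delta(x)=1-x^2\quad(\delta>0).
\end{equation}
For $\delta>0$, $A_\delta$ is an even, real analytic Schwartz function. It has a nondegenerate maximum at $0$ and decreases strictly for $x>0$.

Formally, the density $\rho=|\psi|^2$ and the velocity $v=\eps\imag(\psi_x/\psi)$ satisfy in the limit
\begin{equation}\label{euler}
 \rho_t+(\rho v)_x=0,\qquad v_t+vv_x=\rho_x .
\end{equation}
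For the data $A_0$, Talanov \cite{Tal65} found the exact solution
\begin{equation}\label{talanov}
 \rho=\frac1w\Big(1-\frac{x^2}{w^2}\Big)_+,\qquad v=\frac{\dot w}{w}x,\qquad \ddot w=-\frac2{w^2},\quad w(0)=1,\quad \dot w(0)=0 .
\end{equation}
This is a classical model of self-focusing. The support contracts at once, and all of the mass reaches the origin at $t=\pi/4$. Suleimanov \cite{Sul17} proposed that dispersion resolves the collapse through a special solution of Painlev\'e-III type, now called the rogue wave of infinite order \cite{BLM20}.

System \eqref{euler} is elliptic, so rigorous results beyond short times rest on inverse scattering \cite{ZS72}. The exact scattering data are rarely known. For even, analytic, bell-shaped $q$, Kamvissis, McLaughlin and Miller \cite{KMM03} therefore changed the problem. Put
\begin{equation}\label{BS}
 \Phi(is)=\int_\R\sqrt{(q(x)^2-s^2)_+}\dd x,\qquad \eps=\frac{\Phi(0)}{\pi N},\qquad \Phi(is_j)=\big(j+\tfrac12\big)\pi\eps,\quad 0\le j<N.
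\end{equation}
The \emph{semiclassical soliton ensemble} $\tilde\psi$ is the reflectionless solution with eigenvalues $is_j$ and proportionality constants $\pm(-1)^j$. The overall sign does not affect $|\tilde\psi|$.

The ensemble converges to $q$ at $t=0$ \cite{Mil02}. Whether $\psi$ and $\tilde\psi$ have the same limit for $t>0$ was left open in \cite{KMM03}. The evidence has been favorable. For $q=\operatorname{sech}x$ the two solutions coincide \cite{SY74}. For analytic data the true solution follows \eqref{euler} for a short time \cite{Ger93,Tho08}. The replacement was tested numerically for Gaussian data in \cite{LLV12}, and the error it makes in the scattering data was bounded in \cite{FK20,HK21}. For the semicircle, the best result known to us is that of Buckingham, Jenkins and Miller \cite{BJM25}, who proved Suleimanov's prediction for the soliton ensemble. We show that for the data \eqref{family} with small $\delta\geq0$, the Cauchy problem and the ensemble have different limits.

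Our method comes from the work of Jenkins and McLaughlin on the square barrier \cite{JM14}. They observed that for compactly supported data the exact reflection coefficient $r$ interpolates the norming constants, so that it removes all poles from the Riemann--Hilbert problem. Inside the support they use $r-r_0$ instead, where $r_0$ is the reflection from the nearer edge alone. This exchanges the eigenvalues for the singularities of $r_0$, which for a barrier form a branch cut. At a square root edge we find that $r_0$ has a string of poles. These poles are too sparse for their contributions to cancel, and each carries the mass of one soliton.

We use some further known ideas. Changing the interpolant from one region to another is a device of \cite{KMM03,Mil02}. Transporting a solution of the Lax pair from a finite base point is the basis of \cite{BM19}. In place of a parametrix we use limits of subharmonic functions, as is customary in rational approximation \cite{GR87}.

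\subsection{Statement of the main results}
We say that $q$ has a \emph{square root edge} at $0$ if the following hold.
\begin{itemize}
\item $q\ge0$ is continuous and supported in an interval $[0,X]$, and $q>0$ on some interval $(0,x_*)$.
\item The restriction of $q^2$ to $[0,x_*)$ extends to a function $\varrho$ that is analytic near $[0,x_*)$, and $\beta:=\varrho'(0)>0$.
\end{itemize}
No smoothness is required beyond $x_*$. Set
\[
 T=\frac12\int_0^{x_*}\frac{\dd x}{q(x)} .
\]
For $q(x)=A_0(x-1)$ we have $X=x_*=2$, $\beta=2$ and $T=\pi/2$.

\begin{thm}\label{thm: edge}
Let $q$ have a square root edge at $0$, and let $\psi$ be the $L^2$ solution of \eqref{nls}. For each $t\in(0,T)$ there is a constant $C$ such that, for every sufficiently small $x>0$ and any times $t_\eps\to t$,
\[
 \limsup_{\eps\downarrow0}\left|\,\int_{-\infty}^x|\psi(x',t_\eps)|^2\dd x'-\frac{\sqrt3}{\pi\beta}\Big(\frac xt\Big)^4\right|\le Cx^5 .
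\]
\end{thm}

\begin{thm}\label{thm: ensemble}
There are constants $c,\delta_0>0$ such that for every $\delta\in[0,\delta_0)$, the solution $\psi$ of \eqref{nls} with $q=A_\delta$ and the soliton ensemble $\tilde\psi$ of $A_\delta$ satisfy
\[
 \liminf_{N\to\infty}\int_{|x|>3/4}|\psi(x,\tfrac\pi4)|^2\dd x\ge 2c,\qquad
 \limsup_{N\to\infty}\int_{|x|>1/4}|\tilde\psi(x,\tfrac\pi4)|^2\dd x\le c .
\]
Here $\eps$ and $N$ are related by \eqref{BS}.
\end{thm}

We add some comments on these results.
\begin{enumerate}[1.]
\item The total masses of $\psi$ and $\tilde\psi$ have the same limit. Hence, by Theorem \ref{thm: ensemble}, the densities $|\psi|^2$ and $|\tilde\psi|^2$ have no common weak limit point at $t=\pi/4$. The analysis of ensembles is unaffected, but its conclusions cannot in general be transferred to the Cauchy problem.
\item Talanov's density vanishes near $x=\pm1$ for every $t>0$. By Theorem \ref{thm: edge}, it is not the limit of $|\psi|^2$ at any $t\in(0,\pi/4]$, along any sequence $\eps\to0$. The true pulse stays attached to the ends of its initial support.
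\item For the semicircle, no profile that carries the whole mass can describe $\psi$ near the focus, even after a shift of the focal point or time. We do not decide whether a smaller part of the mass collapses. We also do not prove that $|\psi|^2$ converges.
\end{enumerate}

\subsection{Outline of the rest of the paper}
Section \ref{sec: forward} estimates the exact scattering data and locates the poles of $r_0$. Section \ref{sec: inverse} treats the inverse problem near the edge and proves Theorem \ref{thm: edge}. Section \ref{sec: ensemble} treats the ensembles and proves Theorem \ref{thm: ensemble}.

We close with notation. We write $y=\imag z$, $e_1,e_2$ for the standard basis of $\C^2$, $\sigma_j$ for the Pauli matrices, and $[W]$ for the line spanned by $W\in\C^2$. Limits are taken along a sequence $\eps=\eps_n\to0$, and the index is usually omitted. For a scalar or vector function $F$ and a continuous function $V$,
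\[
 F\preceq V\quad\text{means}\quad \limsup_{\eps\to0}\,\sup_K\big(\eps\log|F|-V\big)\le0\quad\text{for every compact }K
\]
in the set under discussion. We call $F$ analytic on a domain if it is analytic near each compact subset for all large $n$. Three standard facts are used for such $F$.
\begin{enumerate}
\item[(S1)] If $\eps\log|F|\le V_\eps$, where $V_\eps\to V$ in $\Lloc$ and $V$ is continuous, then $F\preceq V$.
\item[(S2)] If $\eps\log|F|$ is locally uniformly bounded above, then either it tends to $-\infty$ locally uniformly, or a subsequence converges in $\Lloc$ to a subharmonic function $V$. Along that subsequence, $\limsup\eps\log|F(z_n)|\le V(z)$ whenever $z_n\to z$.
\item[(S3)] If $F\preceq V$ with $V$ harmonic, and $\eps\log|F(z_n)|-V(z_n)\to0$ for points $z_n$ in a compact subset, then $\eps\log|F|\to V$ in $\Lloc$.
\end{enumerate}
Here (S1) follows from the sub-mean value inequality, (S2) is \cite[Theorem 4.1.9]{Hor}, and (S3) follows from (S2) and the maximum principle.

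\section{Forward scattering of data with a square root edge}\label{sec: forward}

\subsection{Jost solutions, pole removal, and mass}
The Lax pair for \eqref{nls} is
\begin{equation}\label{lax}
 \eps W_x=\mathcal LW,\quad \mathcal L=\begin{pmatrix}-iz&\psi\\-\bar\psi&iz\end{pmatrix},\qquad
 \eps W_t=\left[z\mathcal L+\frac i2\begin{pmatrix}|\psi|^2&\eps\psi_x\\ \eps\bar\psi_x&-|\psi|^2\end{pmatrix}\right]W .
\end{equation}
Let $\theta=xz+tz^2$. If $\psi$ is a Schwartz solution and $z\in\C^+$, the two equations have simultaneous solutions $\phi^\pm=m^\pm e^{\pm i\theta/\eps}$, analytic in $z$. They are normalized by $m^-\to e_1$ as $x\to-\infty$ and $m^+\to e_2$ as $x\to+\infty$.

Where $\phi_1^-(0,0,z)\neq0$, let $\chi$ be the simultaneous solution that equals $e_2/\phi_1^-(0,0,z)$ at $x=t=0$. Then $\det(\phi^-,\chi)=1$, and every solution can be written as
\begin{equation}\label{coords}
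 W=b_W\phi^-+a_W\chi,\qquad a_W=\det(\phi^-,W),\qquad b_W=\frac{W_1}{\phi_1^-}\Big|_{x=t=0}.
\end{equation}
Put $r_W=b_W/a_W$. For $W=\phi^+$ we write simply $a,b,r$. Then
\begin{equation}\label{difference}
 r_W-r=\frac{\det(W,\phi^+)}{a_W\,a}.
\end{equation}
These coefficients depend only on the initial data. If the data vanish for $x<0$, then $(b_W,a_W)$ are the components of $W$ at $x=t=0$, and $r$ is the reflection coefficient from the left.

Write $M^-(x,t)=\int_{-\infty}^x|\psi|^2$ and $M^+(x,t)=\int_x^{\infty}|\psi|^2$.

\begin{lem}\label{lem: mass}
Let the initial data be a Schwartz function, or an $L^2$ function supported in $[0,X]$. For each $(x,t)$ there are analytic functions $m^\pm:\C^+\to\C^2$ with $|m^\pm|\le1$ such that
\begin{equation}\label{pole removal}
 F:=\frac{m^+}{a}-r\,e^{-2i\theta/\eps}\,m^-
\end{equation}
is analytic wherever $\phi_1^-(0,0,z)\ne0$, and
\begin{equation}\label{mass}
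 M^\pm(x,t)\ge-\frac{2\eps}{\pi}\int_\R\log|m^\pm(p+iy)|\dd p\qquad\text{for every }y>0.
\end{equation}
\end{lem}

\begin{proof}
For Schwartz data take the Jost functions. By \eqref{coords}, $F=\chi e^{-i\theta/\eps}$, which is analytic. The identities $\eps\partial_x|m^-|^2=-4y|m_2^-|^2$ and $\eps\partial_x|m^+|^2=4y|m_1^+|^2$ give $|m^\pm|\le1$. So $-\log|m_1^-|$ is nonnegative and superharmonic, and for $R>0$
\[
 -\log|m_1^-(i(y+R))|\ge-\frac1\pi\int_\R\frac{R}{p^2+R^2}\log|m^-(p+iy)|\dd p .
\]
The usual large $z$ expansion gives $m_1^-(iR)=1-M^-/(2\eps R)+o(1/R)$. Multiply the inequality by $R$ and let $R\to\infty$ to get \eqref{mass} for $M^-$. For $M^+$ use $m_2^+$.

For $L^2$ data, fix $\eps$ and approximate in $L^2$ by data in $C_c^\infty(0,X)$. The solutions converge in $L^2$ at time $t$ \cite{Tsu87}, and $a,b$ converge locally uniformly. By Montel's theorem the functions $m^\pm$ converge along a subsequence. Then $F$ converges uniformly on circles that avoid the zeros of $a$, so its limit is analytic. Inequality \eqref{mass} passes to the limit by Fatou's lemma.
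\end{proof}

\subsection{Two sequences of data and a WKB lemma}
We treat two sequences of initial data $q_n$ together.
\begin{itemize}
\item \emph{Case I:} $q_n=q$ has a square root edge at $0$.
\item \emph{Case II:} $q_n(x)=A_{\delta_n}(x-1)$ with $0<\delta_n\to0$. Here $q(x)=A_0(x-1)$ and $\varrho(x)=x(2-x)$.
\end{itemize}
In the rest of this section $t=0$. For complex $x$, both $\psi$ and $\bar\psi$ in $\mathcal L$ stand for the analytic continuation of $q_n$.

In Case II we have $q_n=e^\ell$, where $e^{2\ell}+\delta\ell=\varrho(x)$ and $\delta=\delta_n$. Up to affine changes of variable, $\ell\mapsto e^{2\ell}+\delta\ell$ is the classical map $\ell\mapsto \ell+e^\ell$. It takes the strip $|\imag\ell|<\pi/2$ conformally onto the plane slit along the two half-lines
\begin{equation}\label{slits}
 \tfrac\delta2\big(\log\tfrac\delta2-1\pm i\pi\big)+(-\infty,0],
\end{equation}
and the tips of the slits come from nondegenerate critical points. So $q_n$ is analytic in the simply connected domain obtained by removing from $\C$ the four arcs that $\varrho$ maps onto \eqref{slits}. At the tip of each arc, $q_n$ has a square root branch point with nonzero coefficient. The defining equation gives
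\begin{equation}\label{qn bound}
 |q_n|^2\le2|\varrho|+C\delta\log(1/\delta).
\end{equation}
By the implicit function theorem, $q_n\to\sqrt\varrho$ uniformly under continuation from $(0,2)$ along any fixed compact path that avoids $0$ and $2$. With \eqref{qn bound}, this gives uniform convergence on $[0,2]$, and on paths in $\C^+$ that end at $0$ nontangentially. On $\R\setminus(0,2)$ we have $q_n\le\min\{q_n(0),e^{\varrho/\delta}\}$. Thus $q_n\to q$ in $L^1\cap L^\infty(\R)$.

The tails do not matter. The ratio $w=W_2/W_1$ of any solution satisfies
\begin{equation}\label{riccati}
 \eps w_x=2izw-q_n(1+w^2).
\end{equation}
For $W=\phi^-$ we also have $\eps\,\partial_x\log m_1^-=q_nw$. Therefore, if $y>q_n(0)$,
\begin{equation}\label{tails}
 \Big|\frac{m_2^-}{m_1^-}\Big|\le\frac{q_n(0)}y,\qquad |\eps\log m_1^-|\le\int_{-\infty}^0q_n\qquad(x\le0).
\end{equation}
Both bounds tend to $0$ with $\delta$, uniformly in $\eps$. The same holds for $m^+$ on $x\ge X$, with the components exchanged.

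\begin{lem}\label{lem: wkb}
Let $\mathcal A_n\to\mathcal A$ uniformly on $[0,1]$ be continuous $2\times2$ matrices, and let $\mathcal A(\tau)$ have eigenvalues $\pm\lambda(\tau)$ with $\re\lambda>0$. Suppose that $\eps_n\dot W_n=\mathcal A_nW_n$, and that $[W_n(0)]$ stays away from the eigenline of $-\lambda(0)$. Then, locally uniformly in $\tau\in(0,1]$, the line $[W_n(\tau)]$ tends to the eigenline of $\lambda(\tau)$, and
\[
 \eps_n\log\frac{|W_n(\tau)|}{|W_n(0)|}\to\int_0^\tau\re\lambda .
\]
\end{lem}

\begin{proof}
Choose a $C^1$ matrix $E$ within $\eta$ of a continuous matrix that diagonalizes $\mathcal A$. For large $n$, $V=E^{-1}W_n$ satisfies $\eps\dot V=(\lambda\sigma_3+O(\eta))V$. The ratio $w=V_2/V_1$ satisfies $\eps\dot w=-2\lambda w+O(\eta)(1+|w|^2)$, and $|w(0)|\le K$ with $K$ independent of small $\eta$. So for small $\eta$ we have $|w|\le Ke^{-c\tau/\eps}+C\eta$ and $\eps\frac{d}{d\tau}\log|V_1|=\re\lambda+O(\eta)$. Let $\eta\to0$.
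\end{proof}

We apply the lemma to $\mathcal A=\dot x\,\mathcal L$ on the smooth pieces of a path $x(\tau)$. Allowing $z_n\to z$ shows that the conclusions are locally uniform in $z$.

Let $\Sigma=(0,i\max q]$. For $z\in\C^+\setminus\Sigma$ and real $x$, let $\nu=\sqrt{z^2+q(x)^2}$ with $\imag\nu>0$. Apply Lemma \ref{lem: wkb} to $\phi^+$, going from $X$ to $0$. We find that $[\phi^+(x)]$ tends to the eigenline of $\mathcal L$ with eigenvalue $i\nu$, which is $[e_2]$ at $x=0$. With \eqref{tails} we obtain, locally uniformly in $\C^+\setminus\Sigma$,
\begin{equation}\label{a asymp}
 \eps\log|a|\to U(z):=\int_0^X\imag(\nu-z)\dd x,\qquad
 \eps\log\frac{|\phi^+(x)|}{|a|}\to-\int_0^x\imag\nu,\qquad r\preceq0 .
\end{equation}
The function $U$ extends continuously to $\C^+$. Since $|a|\le1$, (S2) shows that $\eps\log|a|\to U$ in $\Lloc(\C^+)$. Moreover
\begin{equation}\label{U facts}
 0\le-U\le C\min\{y,|z|^{-1}\},\qquad -\frac2\pi\int_\R U(p+iy)\dd p=\int_\R q^2\quad(y>\max q).
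\end{equation}
The last identity holds because $\nu-z-q^2/(2z)$ is analytic for $y>\max q$ and is $O(z^{-3})$. Finally, $b\preceq0$ in $\C^+$ by \eqref{tails} and $|m^+|\le1$.

\subsection{The reflection coefficient of the edge}\label{sec: edge}
Fix $t_1\in(0,T)$, and choose $x_1\in(0,x_*)$ with $\int_0^{x_1}q^{-1}>2t_1$. For small $z$, the function $z^2+\varrho$ has one simple zero $x_0(z)=-z^2/\beta+O(z^4)$ near $[0,x_1]$. Langer's variable $\xi(x,z)$ is defined by
\[
 \tfrac23\,\xi^{3/2}=\int_{x_0(z)}^x\sqrt{z^2+\varrho}\,.
\]
It is analytic in $(x,z^2)$ near $[0,x_1]\times\{0\}$ and real for real $(x,z^2)$, and $\xi_x(x,0)>0$ on $[0,x_1]$. So for small $z$ it is a conformal function of $x$ on a fixed thin rectangle around $[0,x_1]$. The eigenvalues of the limiting matrix $\mathcal L$ are $\pm i\xi^{1/2}\xi_x$.

Write $\xi(0,z)=\omega(z)^2$, where $\omega=\beta^{-1/3}z+O(z^3)$ is odd and is real on $\R$. Define
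\begin{gather*}
 g(z)=\tfrac23\omega(z)^3=\frac{2z^3}{3\beta}+O(z^5),\qquad D=\{|\omega|<\omega_0\},\qquad D^+=D\cap\C^+,\\
 H=\{z\in D:-\tfrac\pi3<\arg\omega<\tfrac{2\pi}3\},\qquad \Lambda=\{z\in D:\arg\omega=\tfrac{2\pi}3\},
\end{gather*}
where $\omega_0$ is small. Let $U_0$ be the continuous function on $D$ with
\[
 U_0=-\imag g\ \text{ on }H,\qquad U_0=\imag g\ \text{ on }{-H}.
\]
Near $\Lambda$ we have $U_0=|\imag g|$. So in $D^+$ the measure $\mu=\frac1{2\pi}\Delta U_0$ is carried by $\Lambda$, and
\begin{equation}\label{mu}
 \dd\mu=\frac1\pi|g'(z)|\,|\mathrm{d}z| .
\end{equation}

Take $\arg\xi\in(-\frac{2\pi}3,\frac{4\pi}3)$. Call a path \emph{progressive} if $\imag\xi^{3/2}$ has negative derivative along it. Fix a small $d>0$, define $x_b$ by $\xi(x_b,0)=de^{i\pi/3}$, and take $\omega_0$ small in terms of $d$. There are progressive paths in the upper half-plane from $x_b$ to the following real points.
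\begin{enumerate}[(a)]
\item The point $x_1$. At $z=0$, take the preimage of a straight segment in the $\xi^{3/2}$-plane. This path remains progressive for $z\in D$.
\item Any real $x'$ such that $\xi'=\xi(x',z)$ has $0<|\xi'|<d/100$ and $\arg\xi'\in(-\frac{2\pi}3,\frac{4\pi}3)$. In the $\xi$-plane, go straight from $\xi(x_b,z)$ to $\xi'+\frac d2e^{i\pi/3}$, and then straight to $\xi'$. On the first leg, $\arg\xi$ and $\arg(-\dot\xi)$ are close to $\frac\pi3$. On the second leg, $\arg(-\dot\xi\,\xi^{1/2})=\frac\pi3+\frac12\arg\xi\in(0,\pi)$.
\end{enumerate}

Let $f$ be the solution of the first equation in \eqref{lax} with
\[
 f(x_b,z)=e^{2i\xi^{3/2}/(3\eps)}\begin{pmatrix}\sqrt\varrho\\ i(z+\xi^{1/2}\xi_x)\end{pmatrix}\bigg|_{x=x_b}.
\]
This is an eigenvector with eigenvalue $i\xi^{1/2}\xi_x$, and $f$ is analytic in $z\in D$. Denote its coefficients \eqref{coords} by $a_0,b_0$. We call $r_0=b_0/a_0$ the reflection coefficient of the edge.

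\begin{prop}\label{prop: r0}
In Cases I and II, with $D$ sufficiently small, the following hold.
\begin{enumerate}[i.]
\item $a_0,b_0\preceq U_0$ in $D^+$, and $\eps\log|a_0|\to U_0$ locally uniformly in $H\cap\C^+$.
\item $r_0-r\preceq-4t_1y\re z$ in $D^+\cap\{\re z>0\}$.
\item The function $k=b_0-ra_0$ satisfies $\eps\log|k|\to\imag g$ locally uniformly in $D^+\cap\{\re z<0\}$.
\item Fix $s>0$ with $is\in D$ and $s<\max q$. There are $c_1>0$ and a function $r_1$, analytic in $\{y>s/2\}$, such that $r_1-r\preceq-c_1$ in $\{y>s/2\}\setminus\Sigma$ and $r_1-r_0\preceq-c_1$ in a disk centered at $is$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem: wkb} on the path (b) with $x'=0$. For $z\in\pm H$ we have $\xi^{1/2}=\pm\omega$ and $\xi^{1/2}\xi_x=\pm z$ at $x=0$. So, locally uniformly,
\begin{equation}\label{f at 0}
 \eps\log|f(0)|\to U_0\ \text{ in }H\cup(-H),\qquad [f(0)]\to[e_2]\ \text{ in }H .
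\end{equation}
By Gronwall's inequality, $\eps\log|f(0)|$ is bounded above on $D$. Thus $\max\{\eps\log|f(0)|,U_0\}\to U_0$ in $\Lloc(D)$, and (S1) gives $f(0)\preceq U_0$ in $D$. With \eqref{tails} this proves i.

By \eqref{difference}, $k=\det(f,\phi^+)/a$. We evaluate this determinant at $x_1$. Continuation from real $z$ gives
\[
 \tfrac23\,\xi(x_1,z)^{3/2}=\pm\Big(g(z)+\int_0^{x_1}\nu\dd x\Big)\qquad(z\in D^+,\ \pm\re z>0).
\]
By the path (a), $\eps\log|f(x_1)|$ tends to minus the imaginary part of this quantity, and $[f(x_1)]$ tends to the eigenline of $\pm i\nu$. For $\re z<0$ the limits of $[f(x_1)]$ and $[\phi^+(x_1)]$ are distinct, so \eqref{a asymp} gives iii. For $\re z>0$ we get $k\preceq-\imag g-2\int_0^{x_1}\imag\nu$. Hence
\[
 r_0-r=\frac k{a_0}\preceq-2\int_0^{x_1}\imag\nu\dd x\le-2y\re z\int_0^{x_1}\frac{\dd x}{\sqrt{|z|^2+q^2}},
\]
where we used $\imag\nu=y\re z/\re\nu$. For small $D$ this gives ii.

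For iv, choose $x_2>0$ with $q\le s/4$ on $[0,x_2]$. Let $W$ be the solution with $W(x_2)=e_2$, and put $r_1=r_W$. For $y>s/2$ and $0\le x\le x_2$ we have $|\nu-z|\le q^2/y\le y/4$. Lemma \ref{lem: wkb} gives $[W(0)]\to[e_2]$ and $\eps\log|a_W|\to\int_0^{x_2}\imag\nu$. So $r_1$ is analytic and $r_1\preceq0$. Evaluating \eqref{difference} at $x_2$ gives
\[
 r_1-r\preceq-2\int_0^{x_2}\imag\nu\le-\tfrac34sx_2\qquad\text{off }\Sigma.
\]
In a disk about $is$ we have $r_1-r_0\preceq0$, by i. On compact subsets of its right half, $r_1-r_0$ is exponentially small, by ii. The two-constants theorem makes it exponentially small on a smaller concentric disk.
\end{proof}

\subsection{The poles of $r_0$}
We next show that the upper bound for $a_0$ is attained on both sides of $\Lambda$. This is where the singularity of the data enters. In Case II that singularity is complex.

\begin{prop}\label{prop: resonances}
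In Case I, $\eps\log|a_0|\to U_0$ in $\Lloc(D^+)$. There is a function $\eps_*(\delta)>0$ such that the same holds in Case II whenever $\eps_n\le\eps_*(\delta_n)$. Consequently, $\eps$ times the counting measure of the zeros of $a_0$ converges vaguely to $\mu$ in $D^+$.
\end{prop}

\begin{proof}
The last statement follows by taking Laplacians. By (S2) and Proposition \ref{prop: r0}.i, it suffices to prove convergence in $\Lloc((-H)\cap\C^+)$.

\emph{Case I.} Take $z=iy$ with $y>\max q$. The ratio $w=\phi_1^+/\phi_2^+$ is real and solves $\eps w_x=2yw+q(1+w^2)$ with $w(X)=0$. It stays in $[-1,0]$, and
\[
 -r(iy)=\frac1\eps\int_0^Xe^{-2yx/\eps}q\,(1+w^2)\dd x\ge c\,\eps^{1/2}.
\]
By (S3), $\eps\log|r|\to0$ in $\Lloc(\C^+\setminus\Sigma)$. So in a closed disk contained in $D^+\cap\{\re z>0\}$ there are points $z_n$ with $\eps\log|r(z_n)|\to0$. By Proposition \ref{prop: r0}.ii the same holds for $r_0$.

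In Case I, $b_0=f_1(0)$ and $a_0=f_2(0)$ are defined on all of $D$. By \eqref{f at 0} and (S3), $\eps\log|b_0|\to U_0$ in $\Lloc(H)$. Now $\sigma_2f(x,-z)$ solves the same equation as $f(x,z)$, and at $x_b$ it lies on the same eigenline. The two solutions therefore differ by a nonvanishing analytic factor that does not depend on $\eps$. So $|a_0(-z)|$ and $|b_0(z)|$ are comparable, locally uniformly. Since $U_0$ is even, the claim follows.

\emph{Case II.} Fix one point $z\in(-H)\cap\C^+$. We show that
\begin{equation}\label{case II goal}
 \liminf_{\delta\to0}\ \liminf_{\eps\to0}\ \eps\log|a_0(z)|\ge U_0(z).
\end{equation}
We then choose $\eps_*(\delta)$ so that, for $\eps\le\eps_*(\delta)$, the quantity $\eps\log|a_0(z)|$ is at least the inner limit minus $\delta$. Fact (S3) finishes the proof.

Write $Q=A_\delta(\cdot-1)$. Let $x_\delta\in\C^+$ be its branch point near $0$, and let $C_\delta$ be the cut that ends there. Near the origin, $C_\delta$ tends in $C^1$ to the negative real axis as $\delta\to0$. Fix a small $\eta>0$, and then a $\delta$ that is small in terms of $\eta$. By \eqref{qn bound}, for $|x|\le3\eta$ the matrix $\mathcal L$ has an eigenvalue $\lambda$ close to $-iz$, with eigenline close to $[e_1]$. On nearly horizontal paths directed to the right, $\re(\lambda\dot x)>0$. We bring two solutions to $x_\delta$.
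\begin{itemize}
\item For $f$, follow the path (b) towards $x'=-\eta$ until it meets $C_\delta$. Then follow the upper bank of $C_\delta$.
\item For $\phi^-$, start at $-2\eta$, where \eqref{tails} applies. Follow the segment towards the point of $C_\delta$ with real part $-\eta$ until it meets $C_\delta$. Then follow the lower bank.
\end{itemize}
On the path (b), $Q$ is uniformly close to $\sqrt\varrho$. Since $z\in-H$, the eigenvalue followed along this path is $\lambda$ near $-\eta$. So Lemma \ref{lem: wkb} applies to both solutions as $\eps\to0$ with $\delta$ fixed. On the two banks, both follow the eigenline of $\lambda$. The parts of the paths inside $|x|\le3\eta$ have length $O(\eta)$, so
\begin{equation}\label{sizes}
 \liminf_{\eps\to0}\eps\log|\phi_1^-(x_\delta)f_1(x_\delta)|\ge U_0(z)-C\eta .
\end{equation}

It remains to bound the angle between the two solutions from below. Let $w_0$ be the small root of $2izw=Q(1+w^2)$, so that $\lambda=-iz+Qw_0$. It is an analytic function of $Q$ with nonzero derivative. Hence on the two banks
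\[
 \partial_xw_0=\pm\kappa\,(x_\delta-x)^{-1/2}+O(1),\qquad\kappa\ne0 .
\]
For either solution, let $w$ be the ratio of the second component to the first, and put $e=w-w_0$. By Lemma \ref{lem: wkb}, $e\to0$ uniformly on a final piece of the bank. By \eqref{riccati},
\[
 \eps\,\partial_xe=-(2\lambda+Qe)\,e-\eps\,\partial_xw_0 .
\]
Integrate this as a linear equation for $e$, and rescale $x_\delta-x$ by $\eps$. Dominated convergence gives
\[
 e(x_\delta)=\mp\kappa\Big(\frac{\pi\eps}{2\lambda(x_\delta)}\Big)^{1/2}(1+o(1)),
\]
with opposite signs for $f$ and $\phi^-$. Both solutions are continuous at the tip $x_\delta$, so their Wronskian $a_0$ can be evaluated there. It equals $\phi_1^-f_1$ times the difference of the two values of $e$. Thus $|a_0|\ge c\,\eps^{1/2}|\phi_1^-(x_\delta)f_1(x_\delta)|$. Since $\eta$ is arbitrary, \eqref{sizes} gives \eqref{case II goal}.
\end{proof}

\begin{rem}
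The following interpretation is not used in the proofs. In the second quadrant, $r_0-r$ behaves like $E/(1+\gamma E)$, where $E=e^{-2ig/\eps}$ and $\gamma$ has size $\eps^{1/2}$. Its expansion in powers of $E$ is a multi-harmonic expansion like the one in \cite{JM14}. It counts repeated reflections between the edge and the turning point. The soliton ensemble keeps only the first term. The other terms are exponentially small at the eigenvalues, but the series stops converging near $\Lambda$.
\end{rem}

\section{Inverse problem near the edge of the support}\label{sec: inverse}
In this section we prove the following statement, which contains Theorem \ref{thm: edge}.

\begin{prop}\label{prop: main}
Let $t_n\to t\in(0,T)$. In Case I, and in Case II with $\eps_n\le\eps_*(\delta_n)$, every sufficiently small $x>0$ satisfies
\[
 \limsup_{n\to\infty}\left|M^-(x,t_n)-\frac{\sqrt3}{\pi\beta}\Big(\frac xt\Big)^4\right|\le Cx^5 .
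\]
The constant $C$, the function $\eps_*$ and the range of $x$ depend only on $q$ and $t$.
\end{prop}

Choose the parameter $t_1$ of Section \ref{sec: edge} in $(t,T)$. Replacing $t_n$ by $t$ in $\theta$ does not affect any relation $\preceq$, so we do not distinguish them in the exponents. Put
\[
 h=\frac{x}{2t},\qquad h_1=\frac{x}{2(t_1-t)},\qquad\text{so that}\quad \imag\theta=2ty(\re z+h).
\]
For a measure $\mu'$ in $\C^+$, define
\[
 P[\mu'](z)=\int\log\Big|\frac{z-\bar\zeta}{z-\zeta}\Big|\dd\mu'(\zeta),\qquad \mathcal M[\mu']=4\int\imag\zeta\dd\mu'(\zeta).
\]
On any horizontal line above the support of $\mu'$,
\begin{equation}\label{green mass}
 \frac2\pi\int_\R P[\mu'](p+iy)\dd p=\mathcal M[\mu'] .
\end{equation}
Let $\mu_h$ be the restriction of $\mu$ to $\re z\ge-h$. The point of $\Lambda$ with modulus $\tau$ is $\tau e^{2\pi i/3}(1+O(\tau^2))$. By \eqref{mu}, $\dd\mu=\frac{2}{\pi\beta}\tau^2(1+O(\tau^2))\dd\tau$. The range of $\tau$ for $\mu_h$ is $0\le\tau\le2h+O(h^3)$. Therefore
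\begin{equation}\label{mu h}
 \mathcal M[\mu_h]=\frac{\sqrt3}{\pi\beta}(2h)^4+O(h^6),\qquad
 P[\mu_h](z)\le Ch^2\int_0^{3h}\log\Big(1+\frac{6h}{\big||z|-\tau\big|}\Big)\dd\tau\le Ch^3 .
\end{equation}
The second bound expresses the sparseness of the poles. Their potential is $O(h^3)$, whereas $\imag\theta$ is of order $h^2$ on most of the support of $\mu_h$.

\subsection{Exchanging the eigenvalues for the poles of $r_0$}
Let $Y=1+\max q$, and consider the rectangles
\[
 \Omega_0=(-h,h_1)\times(0,s),\qquad \Omega_1=(-h,h_1)\times(s,Y)
\]
in the $z$-plane. With $F$ as in \eqref{pole removal}, define
\begin{equation}\label{G}
 G=\begin{cases}
 F+r_je^{-2i\theta/\eps}m^-=m^+/a+(r_j-r)e^{-2i\theta/\eps}m^-, & z\in\Omega_j,\ j=0,1,\\
 m^+/a, & \text{elsewhere in }\C^+ .
 \end{cases}
\end{equation}
This is one column of the pole removing transformation of \cite{JM14}. In any compact subset of $\C^+$, for large $n$, the only poles of $G$ are zeros of $a_0$ in $\overline{\Omega_0}$.

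\begin{lem}\label{lem: G}
For sufficiently small $x>0$,
\[
 m^+\preceq U+P[\mu_h]\quad\text{in }\{y>Y\},\qquad a_0G\preceq U_0+P[\mu_h]\quad\text{in }\Omega_0 .
\]
\end{lem}

\begin{proof}
For small $\eta>0$, let $K_\eta=[-h-\eta,h_1+\eta]\times[\eta/2,s+\eta]\subset D^+$. Let $B=\prod(z-\zeta)/(z-\bar\zeta)$ be the Blaschke product over the zeros of $a_0$ in $K_\eta$, counted with multiplicity. Put $P_\eta=P[\mu|_{K_\eta}]$, which is continuous. Since $\mu(\partial K_\eta)=0$, Proposition \ref{prop: resonances} gives $\eps\log|B|\to-P_\eta$ in $\Lloc(\C^+)$. We have $|B|\le1$, $b_0\preceq U_0$ and $\eps\log|a_0|\to U_0$ in $\Lloc$. So (S1) gives
\begin{equation}\label{Br0}
 Br_0\preceq0\quad\text{in the interior of }K_\eta .
\end{equation}

The function $BG$ is piecewise analytic in the rectangle $\mathcal R=[-1/\eta,1/\eta]\times[\eta,1/\eta]$. Each of its additive jumps is $Be^{-2i\theta/\eps}m^-$ times the difference of two of $r,r_0,r_1$. All jumps are $\preceq0$, for the following reasons.
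\begin{itemize}
\item On the left side of $\Omega_0$ we have $\imag\theta=0$. Use \eqref{Br0} and $r\preceq0$.
\item On the right side of $\Omega_0$ we have $2\imag\theta=4t_1yh_1$. Use Proposition \ref{prop: r0}.ii.
\item On $\partial\Omega_1$ we have $2\imag\theta\le Cx<c_1$. Use Proposition \ref{prop: r0}.iv; for small $x$, the bottom side of $\Omega_1$ lies in the disk given there.
\end{itemize}
On $\partial\mathcal R\setminus\Omega_0$, we have $|G|\le1/|a|$, so $G\preceq C\eta$ by \eqref{U facts}. Next, $aF=m^+-be^{-2i\theta/\eps}m^-$ and $b\preceq0$, so (S1) gives $F\preceq2(\imag\theta)_+-U$ in $\C^+$. With \eqref{Br0} this shows $BG\preceq C\eta$ on $\partial\mathcal R\cap\overline{\Omega_0}$ as well. The constant $C$ does not depend on $\eta$.

Cauchy's formula expresses $BG$ through its jumps and its values on $\partial\mathcal R$. Hence $BG\preceq C\eta$ inside $\mathcal R$, off the jump contours. The functions $m^+=aG$ for $y>Y$ and $a_0G=a_0F+b_0e^{-2i\theta/\eps}m^-$ in $\Omega_0$ are analytic. So (S1) yields both assertions inside $\mathcal R$, with $P_\eta+C\eta$ in place of $P[\mu_h]$. Finally, $P_\eta\to P[\mu_h]$ uniformly as $\eta\to0$.
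\end{proof}

\subsection{The upper bound for the mass}
Apply \eqref{mass} to $m^+$ on the line $y=Y+1$. Fatou's lemma, Lemma \ref{lem: G}, \eqref{U facts} and \eqref{green mass} give
\[
 \liminf M^+\ge\int_\R q^2-\mathcal M[\mu_h].
\]
Mass is conserved, so $M^-+M^+=\int q_n^2\to\int q^2$. Therefore
\begin{equation}\label{upper}
 \limsup M^-\le\mathcal M[\mu_h].
\end{equation}

\subsection{The lower bound for the mass. Proof of Theorem \ref{thm: edge}}
For a constant $L$ to be chosen, define
\begin{align*}
 \mathcal O&=\{-h<\re z<0,\ \ 0<y<3h,\ \ \imag\theta>Lh^3\},\\
 K&=\{-h\le\re z\le-h^2,\ \ 0<y\le2h,\ \ \imag\theta\ge2Lh^3\}.
\end{align*}
Both sets are convex and $K$ is compact. For small $h$ we have $K\subset\mathcal O\subset\Omega_0$. On $\Lambda$, $y$ is comparable to $|\re z|$. So $K$ contains the support of $\mu_h$, except for arcs of length $O(h^2)$ at its two ends. Thus $\mu'=\mu|_K$ satisfies
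\begin{equation}\label{mu prime}
 \mathcal M[\mu']=\mathcal M[\mu_h]+O(h^5).
\end{equation}
Let $B$ now be the Blaschke product over the zeros of $a_0$ in $K$. The analytic arc $\Lambda$ meets $\partial K$ in a finite set. Hence $\eps\log|B|\to-P[\mu']$ locally uniformly in $\C^+\setminus K$.

In $\mathcal O$ the functions $a$ and $k$ do not vanish on compact sets for large $n$, by \eqref{a asymp} and Proposition \ref{prop: r0}.iii. Since $r_0-r=k/a_0$, we can solve \eqref{G} for $m^-$:
\begin{equation}\label{solve}
 \frac{m^-}{B}=\frac{e^{2i\theta/\eps}\,a_0G}{kB}-\frac{a_0}{B}\,\frac{e^{2i\theta/\eps}\,m^+}{ka}.
\end{equation}
The last term is analytic in $\mathcal O$. By Lemma \ref{lem: G}, Proposition \ref{prop: r0}.iii and \eqref{mu h}, the first term on the right satisfies, in $\mathcal O\setminus K$,
\[
 \frac{e^{2i\theta/\eps}\,a_0G}{kB}\preceq-2\imag\theta+U_0+P[\mu_h]-\imag g+P[\mu']\le(C-2L)h^3 .
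\]
Here $C$ does not depend on $L$ or $h$. Choose $L=C$. Then this term is exponentially small on a fixed closed curve in $\mathcal O\setminus K$ that surrounds $K$.

Let $S$ be the sum of the principal parts of $m^-/B$. By \eqref{solve}, outside the curve $S$ is the Cauchy integral of the small term. So $S\to0$ uniformly on $\C\setminus\mathcal O$. The function $m^-/B-S$ is bounded and analytic in $\C^+$. Its boundary values have norm at most $1+o(1)$, since $|m^-|\le1$ and $|B|=1$ on $\R$. By the maximum principle, $|m^-|\le2|B|$ on $\C^+\setminus\mathcal O$ for large $n$.

Now apply \eqref{mass} to $m^-$ on the line $y=Y$. Fatou's lemma and \eqref{green mass} give
\begin{equation}\label{lower}
 \liminf M^-\ge\mathcal M[\mu'] .
\end{equation}
Since $2h=x/t$, the estimates \eqref{mu h}, \eqref{upper}, \eqref{mu prime} and \eqref{lower} prove Proposition \ref{prop: main}. In Case I the sequence $\eps_n\to0$ is arbitrary, so Theorem \ref{thm: edge} follows. \qed

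\section{Inverse problem for the soliton ensembles}\label{sec: ensemble}
We return to the centered coordinate of \eqref{family}.

\subsection{Collapse of the ensembles}
For $\delta_n=0$ the next statement is a coarse form of the focusing described in \cite{BJM25}. We need to know that it is stable as $\delta\to0$.

\begin{prop}\label{prop: collapse}
Let $0\le\delta_n\to0$ and $N_n\to\infty$, and let $\tilde\psi_n$ be the ensemble of $A_{\delta_n}$ with $N_n$ solitons. Then for every $d>0$,
\[
 \int_{|x|>d}|\tilde\psi_n(x,\tfrac\pi4)|^2\dd x\to0 .
\]
\end{prop}

\begin{proof}
For $0<\sigma<1$, the set $\{A_\delta^2>\sigma\}$ has length $2(1-\sigma-\frac\delta2\log\sigma)^{1/2}$. Integrating over level sets in \eqref{BS} gives
\[
 \Phi(z)=(1+z^2)\int_0^1\Big(\frac{\tau}{1-\tau}\Big)^{1/2}\Big(1+\frac\delta2\,\frac{\log\sigma}{\sigma-1}\Big)^{1/2}\dd\tau,\qquad\sigma=1-\tau(1+z^2).
\]
For $z\in\C^+$ we have $\sigma\notin(-\infty,0]$. Then $\log\sigma/(\sigma-1)=\int_0^1(1+u(\sigma-1))^{-1}\dd u$ is not a negative real number. So $\Phi$ is analytic in $\C^+$, and $\Phi\to\frac\pi2(1+z^2)$ locally uniformly as $\delta\to0$.

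It follows that the measures $\eps\sum_j\delta_{is_j}$, whose total masses tend to $\frac12$, converge weakly to the measure $\tilde\mu=s\dd s$ on $\{is:0\le s\le1\}$. For the ensemble, $a=\prod_j(z-is_j)/(z+is_j)$ and the total mass is $4\eps\sum_js_j$. Therefore $\eps\log|a|\to-P[\tilde\mu]$ in $\Lloc(\C^+)$, and the total mass tends to $\mathcal M[\tilde\mu]$. The potential $P[\tilde\mu]$ is continuous, and it tends to $0$ uniformly at $\R$ and at infinity.

At $z=is_j$ we have $\phi^+=\pm(-1)^j\phi^-$. By \eqref{BS}, these constants are the values of $\tilde b=\mp ie^{i\Phi/\eps}$. Hence
\[
 \tilde F=\frac{m^+-\tilde b\,e^{-2i\theta/\eps}m^-}{a}
\]
is analytic in $\C^+$. At $(x,t)=(-d,\pi/4)$ we have $\Phi-2\theta\to\frac\pi2+2dz$, so $\tilde be^{-2i\theta/\eps}\preceq-2dy$. By (S1), $\tilde F\preceq P[\tilde\mu]$. The maximum principle, on rectangles that exhaust $\C^+$, improves this to $\tilde F\preceq0$. Therefore
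\[
 m^+\preceq\max\{-P[\tilde\mu],\,-2dy\}.
\]
On a sufficiently high horizontal line the maximum equals $-P[\tilde\mu]$. Now \eqref{mass}, \eqref{green mass} and Fatou's lemma give $\liminf M^+(-d,\pi/4)\ge\mathcal M[\tilde\mu]$. So the mass in $x<-d$ tends to $0$. For the mass in $x>d$, apply the same argument to $(m^--\tilde b^{-1}e^{2i\theta/\eps}m^+)/a$ at $(d,\pi/4)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: ensemble}}
Apply Proposition \ref{prop: main} with $q=A_0(\cdot-1)$ and $t=\pi/4<T$. Fix $x\in(0,1/4)$ so small that the proposition holds and
\[
 3c:=\frac{\sqrt3}{2\pi}\Big(\frac{4x}\pi\Big)^4-Cx^5>0 .
\]
For $\delta=0$, the two inequalities of the theorem follow from Case I and Proposition \ref{prop: collapse}.

Suppose that one of the inequalities fails for a sequence $0<\delta_n\to0$. For each $n$, the corresponding integral is then less than $2c$, or greater than $c$, for infinitely many $N$. Choose such an $N_n\ge n$ with $\eps_n\le\eps_*(\delta_n)$. By Case II of Proposition \ref{prop: main}, the first integral has lower limit at least $3c$ along this sequence. By Proposition \ref{prop: collapse}, the second integral tends to $0$. Either way we have a contradiction. \qed

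\end{document}
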